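\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{The minimum codegree that forces a Steiner system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Steiner system $S(r,q,n)$ is a family of $q$-subsets of an $n$-set which covers every $r$-subset exactly once. Lee asked how large the minimum codegree of a $q$-uniform $n$-vertex hypergraph must be to guarantee that it contains such a system. We answer this question asymptotically for all $q>r\ge1$. Subject to the usual divisibility conditions, the threshold is $(1-2^{-r}+o(1))n$, whatever the block size $q$. For example, it is $(7/8+o(1))n$ for Steiner quadruple systems. The main step is a codegree version of a theorem of Huang and Sudakov on nonnegative edges: if weights on the $r$-sets have nonnegative sum, then some $(q-1)$-set lies in at least $(2^{-r}-o(1))n$ nonnegative $q$-sets.
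\end{abstract}

\section{Introduction}

Let $H$ be a $q$-uniform hypergraph, or $q$-graph, on $n$ vertices. Its \emph{minimum codegree} $\delta(H)$ is the least number of edges containing a set of $q-1$ vertices. How large must $\delta(H)$ be to ensure that some of the edges of $H$ cover every $r$-set exactly once? In such a family every $j$-set with $j\le r$ lies in exactly
$$\lambda_j=\binom{n-j}{r-j}\Big/\binom{q-j}{r-j}$$
edges. So even for the complete hypergraph there are arithmetic restrictions on $n$.

\begin{definition}
Let $q>r\ge1$. A \emph{Steiner system} $S(r,q,n)$ is a family of $q$-subsets of an $n$-set, called blocks, such that every $r$-subset lies in exactly one block. The integer $n$ is \emph{admissible} if $\lambda_0,\dots,\lambda_r$ are integers.
\end{definition}

Keevash \cite{keevash} proved that Steiner systems exist for all large admissible $n$. Other proofs were found by Glock, K\"uhn, Lo and Osthus \cite{gklo} and by Delcourt and Postle \cite{dp-refined}. Linial proposed viewing Steiner systems as high-dimensional perfect matchings. Motivated by this, Lee \cite{lee} asked for the analogue of Dirac's theorem for designs. For Steiner systems his question is the following.

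\begin{problem}\label{problem}
Given $q>r\ge 1$ and a large admissible $n$, which minimum codegree forces an $n$-vertex $q$-graph to contain an $S(r,q,n)$?
\end{problem}

For $r=1$ this is the perfect matching problem. K\"uhn and Osthus \cite{ko} showed that the answer is $(1/2+o(1))n$, and R\"odl, Ruci\'nski and Szemer\'edi \cite{rrs} found the exact value. For $r\ge2$ the work has concentrated on Steiner triple systems, where $(r,q)=(2,3)$. Lee \cite{lee} proved that codegree $0.88n$ is enough, gave a construction with codegree $3n/4-O(1)$, and conjectured that $3/4$ is the right constant. Zheng \cite{zheng} lowered the upper bound to $0.8579n$. Very recently Delcourt, Lesgourgues and Postle \cite{dlp} took up this case in the wider setting of two-dimensional complexes. To the best of our knowledge, the threshold has not been determined, even asymptotically, for any other pair with $r\ge2$.

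Our main theorem applies to all parameters.

\begin{theorem}\label{main}
Let $q>r\ge1$ and $\varepsilon>0$, and let $n$ be admissible and sufficiently large. Then every $n$-vertex $q$-graph $H$ with $\delta(H)\ge(1-2^{-r}+\varepsilon)n$ contains an $S(r,q,n)$.
\end{theorem}

The constant is best possible for every $q$ and $r$, since there are hypergraphs of minimum codegree $(1-2^{-r})n-O(1)$ with no Steiner system (Theorem \ref{tight}). This settles Problem \ref{problem} asymptotically. In particular the constant is $3/4$ for all systems $S(2,q,n)$, and $7/8$ for Steiner quadruple systems $S(3,4,n)$. The proof includes the cases $r=1$ and $(r,q)=(2,3)$, for which we claim no novelty.

Our approach comes from the Manickam--Mikl\'os--Singhi problem. Assign real weights to the $r$-subsets of $[n]$, and call a $q$-set \emph{nonnegative} if the weights of its $r$-subsets have nonnegative sum. Huang and Sudakov \cite{hs} proved that if the total weight is nonnegative and $n$ is large, then there are at least $\binom{n-r}{q-r}$ nonnegative $q$-sets. Their key idea is to add up the inequalities given by the edges of one sign, and to use codegrees to limit how often each weight occurs in the sum. We combine this idea with a bound on how much the weights can cancel, and obtain the following local statement.

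\begin{theorem}\label{local}
Let $q>r\ge1$ and $\varepsilon>0$, and let $n$ be sufficiently large. For every weighting of the $r$-subsets of $[n]$ with nonnegative sum, some $(q-1)$-set lies in at least $(2^{-r}-\varepsilon)n$ nonnegative $q$-sets.
\end{theorem}

By linear programming duality, this is the fractional form of Theorem \ref{main}. The same duality, followed by discharging, underlies the proof of the Nash-Williams conjecture by Delcourt and Postle \cite{dp-nw}. To pass from fractional systems to genuine ones, we construct trades which replace an arbitrary $q$-set by edges of $H$. We then apply the omni-absorber theorem of \cite{dp-refined} and a matching theorem of Ehard, Glock and Joos \cite{egj}, both of which are stated below.

Section \ref{sec-frac} contains the proof of Theorem \ref{local}, in the robust form that we need later. In Section \ref{sec-int} we build the trades and prove Theorem \ref{main}. Section \ref{sec-tight} gives the construction for the lower bound, and the last section lists some open questions.

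Throughout, we identify a hypergraph with its edge set and write $K_n^r$ for the complete $r$-graph on $[n]$. For an $r$-graph $G$, we let $\Delta(G)$ be the largest number of edges containing an $(r-1)$-set. A \emph{clique} of $G$ is a $q$-set all of whose $r$-subsets belong to $G$. A family of cliques \emph{decomposes} $G$ if every edge of $G$ lies in exactly one of them.

\section{Nonnegative edges and fractional Steiner systems}\label{sec-frac}

It is convenient to work with ordered tuples. Let $\Omega$ be a finite set. For a real function $f$ on $\Omega^k$ we write $\E f$ for its average, $\|f\|=\E|f|$, and $f^-=\max(-f,0)$. Thus $\E f^-=(\|f\|-\E f)/2$. For a symmetric function $w$ on $\Omega^k$, define
$$w^{\uparrow}(x)=\sum_{i=0}^k w(x^{(i)}),\qquad x=(x_0,\dots,x_k)\in\Omega^{k+1},$$
where $x^{(i)}$ is $x$ with the coordinate $x_i$ omitted. The first lemma limits the cancellation in this sum.

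\begin{lemma}\label{cancel}
For every $k\ge1$ and every symmetric $w:\Omega^k\to\mathbb{R}$ we have $(k+1)\|w\|\le2^k\|w^{\uparrow}\|$.
\end{lemma}

\begin{proof}
Put $f=w^\uparrow$. We show that $(k+1)\|w\|\le\Lambda_k\|f\|$, where $\Lambda_1=2$, $\Lambda_2=4$, and $\Lambda_k=2^k-1$ for $k\ge3$.

First let $k\le3$. We use the Mazur map, and set $u=\operatorname{sgn}(w)\sqrt{|w|}$. Let $x\in\Omega^{k+1}$ be uniformly random and let $i\ne j$. Given the coordinates other than $x_i$ and $x_j$, the variables $u(x^{(i)})$ and $u(x^{(j)})$ are independent and identically distributed. Hence their product has nonnegative mean, and
\begin{equation}\label{second}
\E\,(u^\uparrow)^2\ge(k+1)\,\E u^2=(k+1)\|w\|.
\end{equation}

Now fix $x$. Add up the absolute values of the positive terms $w(x^{(i)})$, and separately those of the negative terms. Call the larger total $P$ and the smaller one $M$, so that $|f(x)|=P-M$. If $M=0$, then $u^\uparrow(x)^2\le(k+1)P$ by the Cauchy--Schwarz inequality. If $M>0$, each group has at most $k$ terms. Then $|u^\uparrow(x)|=|s-t|$ for some $s\in[\sqrt P,\sqrt{kP}]$ and $t\in[\sqrt M,\sqrt{kM}]$. Since $P\ge M$,
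$$u^\uparrow(x)^2\le\big(\sqrt{kP}-\sqrt M\big)^2\le kP+M-2\sqrt k\,M=k(P-M)+(\sqrt k-1)^2M.$$
Let $\beta=(\sqrt k-1)^2/2$. In both cases
$$u^\uparrow(x)^2\le(k+1)(P-M)+2\beta M=(k+1-\beta)|f(x)|+\beta\sum_{i=0}^k|w(x^{(i)})|.$$
Taking averages and comparing with \eqref{second} gives
\begin{equation}\label{smallk}
(k+1)\|w\|\le\Big(1+\frac{k}{1-\beta}\Big)\|f\|.
\end{equation}
For $k=1,2,3$ we have $\beta=0$, $\beta<1/3$ and $\beta<1/2$, respectively. So the factor in \eqref{smallk} is at most $2$, $4$ and $7$, as required.

For $k\ge4$ we use induction, in the manner of the expansion estimate of Dotterrer and Kahle \cite{dk} for multipartite complexes. For $a\in\Omega$ let $w_a=w(a,\cdot)$, a symmetric function on $\Omega^{k-1}$. Then $f(a,\cdot)-f(b,\cdot)=(w_a-w_b)^\uparrow$, and therefore
$$k\,\E_{a,b}\|w_a-w_b\|\le\Lambda_{k-1}\,\E_{a,b}\|f(a,\cdot)-f(b,\cdot)\|\le2\Lambda_{k-1}\|f\|.$$
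We also have
$$(k+1)w(x^{(0)})=f(x)+\sum_{i=1}^k\big(w(x^{(0)})-w(x^{(i)})\big),$$
and each of the $k$ differences has norm $\E_{a,b}\|w_a-w_b\|$. Thus $(k+1)\|w\|\le(1+2\Lambda_{k-1})\|f\|=\Lambda_k\|f\|$.
\end{proof}

The next lemma is where we use the double counting of Huang and Sudakov. A \emph{line} in $\Omega^q$ is a set obtained by fixing all coordinates but one.

\begin{lemma}\label{count}
Let $q>r\ge1$, let $w:\Omega^r\to\mathbb{R}$ be symmetric, and let $f(x)=\sum_{I\subset[q],\,|I|=r}w(x_I)$ for $x\in\Omega^q$.
\begin{enumerate}
\item[(i)] If $B\subset\Omega^q$ has at most $\alpha|\Omega|$ points on every line, then $\E[f^-1_B]\le\frac{\alpha}{2}\big(2^r\|f\|-\E f\big)$.
\item[(ii)] $\|w\|\le2^{q^2}\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose first that $q=r+1$. Sum the inequality $f^-(x)\le\sum_I w^-(x_I)$ over all $x\in B$. For each $I$, a given value of $x_I$ occurs at most $\alpha|\Omega|$ times. Hence
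$$\E[f^-1_B]\le\alpha(r+1)\,\E w^-=\frac\alpha2\big((r+1)\|w\|-\E f\big),$$
and Lemma \ref{cancel} gives the claim.

For general $q$, fix $z=(x_{r+2},\dots,x_q)$. Group the terms of $f$ according to $J=I\cap[r+1]$. This gives $f(x_1,\dots,x_{r+1},z)=\sum_{J\subsetneq[r+1]}v_{|J|}(x_J)$, where $v_j$ is a symmetric function on $\Omega^j$ depending on $z$. Every such $J$ lies in $r+1-|J|$ of the $r$-subsets of $[r+1]$. So $f(\cdot,z)=v^\uparrow$ for the symmetric function
$$v(y)=\sum_{J\subset[r]}\frac{v_{|J|}(y_J)}{r+1-|J|},\qquad y\in\Omega^r.$$
Apply the first case to $f(\cdot,z)$ and the corresponding slice of $B$, and average over $z$.

(ii) For $r\le k\le q$, let $f_k(x)=\sum_{I\subset[k],\,|I|=r}w(x_I)$ on $\Omega^k$. Then $f_r=w$, $f_q=f$ and $f_k^\uparrow=(k+1-r)f_{k+1}$. By Lemma \ref{cancel}, $\|f_k\|\le2^k\|f_{k+1}\|$ for $r\le k<q$. Multiplying these bounds proves (ii).
\end{proof}

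A \emph{fractional $H$-decomposition} of an $r$-graph $G$ assigns weights $t(Q)\ge0$ to the cliques $Q$ of $G$ which belong to $H$, so that $\sum_{Q\supset e}t(Q)=1$ for every $e\in G$.

\begin{lemma}\label{fractional}
For $q>r\ge1$ and $\varepsilon>0$ there is $\rho\in(0,1/4)$ such that the following holds for large $n$. Let $H$ be a $q$-graph on $[n]$ with $\delta(H)\ge(1-2^{-r}+\varepsilon)n$, and let $G\subset K_n^r$ satisfy $\Delta(K_n^r\setminus G)\le\rho n$. Then $G$ has a fractional $H$-decomposition in which all weights are at most $1/(\rho n^{q-r})$.
\end{lemma}

\begin{proof}
Let $\cB$ be any family of $q$-sets such that every $r$-set lies in at most $\rho n^{q-r}$ of them. We first show that $G$ has a fractional $(H\setminus\cB)$-decomposition.

Let $H'$ be the set of cliques of $G$ in $H\setminus\cB$, and let $\Omega=[n]$. Let $B\subset\Omega^q$ consist of the tuples of distinct vertices which do not form an edge of $H$. Then $B$ has at most $\alpha n$ points on every line, where $\alpha=2^{-r}-\varepsilon$. Let $B'$ consist of the tuples which have a repeated entry, contain an edge of $K_n^r\setminus G$, or form a member of $\cB$. Every tuple outside $B\cup B'$ forms a member of $H'$.

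Fix $r$ coordinates of a tuple so that they form an edge of $G$, and choose the others at random. Every other set of $r$ coordinates includes a random one. So for large $n$ the tuple lies in $B'$ with probability at most
$$q^2/n+2^q\rho+q!\,\rho\le C_0\rho,$$
where $C_0$ depends only on $q$. It lies in $B$ with probability at most $\alpha<1/2$. In particular $H'$ is nonempty when $\rho$ is small.

Suppose that the required decomposition does not exist. By Farkas' lemma there is a weighting $w$ of the edges of $G$ with negative sum for which every member of $H'$ is nonnegative. Add a positive constant to all these weights to make the sum zero. Now every member of $H'$ has positive weight, so $w\ne0$. Regard $w$ as a symmetric function on $\Omega^r$ which vanishes on tuples that are not edges of $G$, and define $f$ as in Lemma \ref{count}. Then $\E f=0$, and $f$ is negative only on $B\cup B'$. The previous paragraph gives $\E[f^-1_{B'}]\le\binom qrC_0\rho\|w\|$. By both parts of Lemma \ref{count},
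$$\frac{\|f\|}{2}=\E f^-\le\E[f^-1_B]+\E[f^-1_{B'}]\le\Big(\frac12-2^{r-1}\varepsilon+2^{q^2+q}C_0\rho\Big)\|f\|.$$
For small $\rho$ this forces $f=0$ and hence $w=0$, a contradiction.

To bound the weights we delete heavy edges, as Lee does in \cite{lee}. Taking $\cB=\emptyset$ shows that fractional $H$-decompositions of $G$ exist. By compactness, there is one, say $t$, whose largest weight is as small as possible. Let $\cB=\{Q:t(Q)>1/(\rho n^{q-r})\}$. Every $r$-set lies in at most $\rho n^{q-r}$ members of $\cB$, so there is a fractional $H$-decomposition $t'$ which vanishes on $\cB$. If $\cB$ were nonempty, then $(1-\eta)t+\eta t'$ would have a smaller largest weight than $t$ for small $\eta>0$. Hence $\cB=\emptyset$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{local}}:
Suppose that the conclusion fails, and let $H$ consist of the negative $q$-sets. Then $\delta(H)\ge(1-2^{-r}+\varepsilon/2)n$ for large $n$. By Lemma \ref{fractional}, $K_n^r$ has a fractional $H$-decomposition $t$. But then $\sum_ew(e)=\sum_{Q\in H}t(Q)\sum_{e\subset Q}w(e)<0$, a contradiction. \qed

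\section{Large codegrees and Steiner systems}\label{sec-int}

The absorbers of \cite{dp-refined} are built from arbitrary $q$-sets, which need not belong to $H$. In the first subsection we show how to exchange any $q$-set for edges of $H$. In the second we use this to prove Theorem \ref{main}.

\subsection{Construction of trades}

Let $q>r\ge0$. An \emph{$(r,q)$-trade} is a $q$-graph $T$ whose edges, called blocks, are divided into two nonempty \emph{sides}. Every $r$-set must lie either in no block, or in exactly one block of each side. The trade is \emph{orthogonal} if any two distinct blocks share at most $r$ vertices. For instance, an orthogonal $(0,q)$-trade consists of two disjoint blocks.

\begin{definition}
Let $T$ be a $q$-graph, let $R\subset V(T)$ and let $0<\alpha\le1$. The pair $(T,R)$ is \emph{$\alpha$-abundant} if for every $\varepsilon>0$ there is $c>0$ with the following property. For large $n$ and every $n$-vertex $q$-graph $H$ with $\delta(H)\ge(1-\alpha+\varepsilon)n$, each injection $R\to V(H)$ extends to at least $cn^{|V(T)\setminus R|}$ embeddings of $T$ in $H$.
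\end{definition}

Deleting edges, while keeping all vertices, preserves abundance. We will use four further facts.
\begin{enumerate}
\item[(A1)] If $T$ has just one edge and this edge is not contained in $R$, then $(T,R)$ is $\alpha$-abundant. Indeed, embed last a vertex of the edge which is outside $R$. It has at least $\varepsilon n-O(1)$ possible images.

\item[(A2)] If $(T,R)$ and $(T',R')$ are $\alpha$-abundant and $V(T)\cap V(T')=R'$, then $(T\cup T',R)$ is $\alpha$-abundant. To see this, embed $T$ and then $T'$. Only a proportion $O(1/n)$ of the resulting maps fail to be injective.

\item[(A3)] Abundance is preserved by \emph{cloning} a vertex $u\notin R$, that is, by adding a new vertex $u'$ and the edge $Q-u+u'$ for every edge $Q\ni u$. Indeed, let $v=|V(T)\setminus R|$ and fix the images of $R$. For each of the at most $n^{v-1}$ embeddings $g$ of $T-u$, let $N(g)$ be the number of ways to extend it to $T$. Since $\sum_g N(g)\ge cn^v$, the Cauchy--Schwarz inequality gives $\sum_g N(g)(N(g)-1)\ge c^2n^{v+1}-n^v$.

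\item[(A4)] Let $T$ be a $(q-1)$-graph such that $(T,R)$ is $2\alpha$-abundant, and let $a,b$ be new vertices. Then $(\{S+a,\,S+b:S\in T\},\,R+a+b)$ is $\alpha$-abundant. The reason is that the common link of any two vertices of $H$ is a $(q-1)$-graph on $n-2$ vertices, with minimum codegree at least $2\delta(H)-n\ge(1-2\alpha+2\varepsilon)n$.
\end{enumerate}

The operations in the next proof are familiar. Suspension produces the octahedra of Graver and Jurkat \cite{gj}. Algebraic trades, orthogonality and splicing are used to construct absorbers in complete hypergraphs; see Keevash \cite{keevash-short} and Delcourt, Kelly and Postle \cite{dkp}. Our task is to combine them without spending more than a factor of $2$ in $\alpha$ each time $r$ increases.

\begin{lemma}\label{trade}
For all $q>r\ge0$ there is an orthogonal $(r,q)$-trade $T$ with a block $F$ such that $(T\setminus\{F\},F)$ is $2^{-r}$-abundant.
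\end{lemma}

\begin{proof}
We use induction on $r$. For $r=0$, take two disjoint blocks and apply (A1). Now let $r\ge1$. We first describe three constructions.

\medskip
\emph{Splicing.} Suppose that two $(r,q)$-trades have a common block $Q$, and that their vertex sets meet exactly in $Q$. Name their sides $\cP,\cN$ and $\cP',\cN'$ so that $Q\in\cN\cap\cP'$. Then $\cP\cup(\cP'\setminus\{Q\})$ and $(\cN\setminus\{Q\})\cup\cN'$ are the sides of a trade. Indeed, an $r$-subset of $Q$ is now covered just once by $\cP$ and once by $\cN'$. Any other $r$-set is covered by at most one of the two trades, and the blocks covering it are unchanged.

\medskip
\emph{The polynomial trade.} Let $m\ge q$ be a prime, and take the vertex set $[q]\times\F_m$. To a polynomial $g$ over $\F_m$ associate the block $\{(i,g(i)):i\in[q]\}$. One side comes from the polynomials of degree less than $r$, and the other from the monic polynomials of degree $r$. By interpolation, each side covers exactly once every $r$-set with distinct first coordinates. Two of these polynomials agree in at most $r$ points. So we get an orthogonal trade, which is $q$-partite.

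\medskip
\emph{The suspension at $(Q,a)$.} Let $Q$ be a $q$-set and let $a\in Q$. Take the $(r-1,q-1)$-trade $T_0$ given by the induction hypothesis, with distinguished block $Q-a$ and with all other vertices new. Call its sides $\cP_0$ and $\cN_0$, and let $b$ be one more new vertex. Let $T'$ have the sides
$$\{S+a:S\in\cP_0\}\cup\{S+b:S\in\cN_0\}\quad\text{and}\quad\{S+b:S\in\cP_0\}\cup\{S+a:S\in\cN_0\}.$$
This is an $(r,q)$-trade. An $r$-set containing both $a$ and $b$ is not covered. An $r$-set containing exactly one of them is covered correctly because $T_0$ is a trade. An $r$-set containing neither lies in at most one block $S$ of $T_0$, by orthogonality, and $S+a$ and $S+b$ are on opposite sides.

The set $Q$ is a block of $T'$, and $T'$ has the following two properties.
\begin{enumerate}
\item[(S1)] Any two distinct blocks which avoid $b$ share at most $r$ vertices.
\item[(S2)] The pair $(T'\setminus\{Q\},Q)$ is $2^{-r}$-abundant.
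\end{enumerate}
Property (S1) follows from the orthogonality of $T_0$. For (S2), embed the block $Q-a+b$ by (A1), embed the other blocks by (A4), and combine these by (A2).

\medskip
We now build $T$. Take a $q$-set $F$ and a vertex $a\in F$. Start with the suspension at $(F,a)$, and \emph{mark} all its blocks which contain $b$. We modify the trade step by step, keeping the following conditions:
\begin{quote}
$F$ is an unmarked block, any two distinct unmarked blocks share at most $r$ vertices, and $(T\setminus\{F\},F)$ is $2^{-r}$-abundant.
\end{quote}
They hold at the start by (S1) and (S2). As long as there is a marked block $Q$, we remove it in one of two ways.

If $Q\cap F\ne\emptyset$, choose $a\in Q\cap F$ and splice in the suspension at $(Q,a)$, using new vertices outside $Q$. Mark the new blocks which contain its vertex $b$. Abundance is preserved by (S2) and (A2). Every newly marked block meets $F$ in a subset of $(Q\cap F)-a$.

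If $Q\cap F=\emptyset$, splice in a polynomial trade having $Q$ as a block, again using new vertices outside $Q$, and mark nothing. Cloning each vertex of $Q$ in turn $m-1$ times produces a complete $q$-partite $q$-graph, which contains this polynomial trade. So abundance is preserved by (A3).

In both cases the new unmarked blocks meet each other, and meet $Q$, in at most $r$ vertices. They meet old blocks only inside $Q$. Thus all the conditions still hold.

Each step replaces a marked block by a bounded number of marked blocks having smaller intersection with $F$. So the process stops. At that point no block is marked, and the trade is orthogonal.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We follow the scheme of refined absorption \cite{dp-refined}. The idea of attaching a private trade to each clique of an absorber is due to Delcourt and Postle \cite{dp-girth}, who used it to obtain designs of high girth.

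An $r$-graph is \emph{divisible} if, for $0\le j<r$, the number of edges containing any $j$-set is a multiple of $\binom{q-j}{r-j}$. An $r$-graph which has a decomposition into cliques is divisible, and $K_n^r$ is divisible when $n$ is admissible. We need the following two results.

\begin{theorem}[Delcourt and Postle \cite{dp-refined}]\label{omni}
For $q>r\ge1$ there is $C\ge1$ such that the following holds for large $n$. Let $X\subset K_n^r$ satisfy $\Delta(X)\le n/C$. Then there are an $r$-graph $A\subset K_n^r\setminus X$ and a family $\cF$ of cliques of $X\cup A$ such that
\begin{enumerate}
\item[(i)] $\Delta(A)\le C\max\{\Delta(X),\,n^{1-1/r}\log n\}$;
\item[(ii)] every edge of $X\cup A$ lies in at most $C$ members of $\cF$;
\item[(iii)] for every divisible $L\subset X$, some subfamily of $\cF$ decomposes $L\cup A$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Ehard, Glock and Joos \cite{egj}]\label{nibble}
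Let $s\ge2$, $\sigma\in(0,1)$ and $\gamma=\sigma/(50s^2)$, and let $D$ be sufficiently large. Consider an $s$-graph with at most $\exp(D^{\gamma^2})$ edges, in which every vertex lies in at most $D$ edges and every pair of vertices in at most $D^{1-\sigma}$ edges. Suppose we are given at most $\exp(D^{\gamma^2})$ sets of edges, each of size at least $D^{1+\sigma}$. Then there is a matching which contains $(1\pm D^{-\gamma})|\cE|/D$ edges from each given set $\cE$.
\end{theorem}

We also use a standard random greedy embedding, whose proof we include.

\begin{lemma}\label{greedy}
Let $J$ be an $r$-graph, let $R\subset V(J)$ contain no edge of $J$, let $v=|V(J)\setminus R|$, and let $c>0$. There is $K$ such that the following holds for every sufficiently small $\eta>0$ and all large $n$. Let $G_0\subset K_n^r$ have $\Delta(G_0)\le\eta n$. Let $\phi_1,\dots,\phi_m:R\to[n]$ be injections such that, for $0\le j<r$, every $j$-set lies in $\phi_i(R)$ for at most $\eta n^{r-j}$ indices $i$. Suppose that each $\phi_i$ comes with a list of at least $cn^v$ injective extensions to $V(J)$. Then we can choose one extension from each list so that the resulting copies of $J$ are edge-disjoint from each other and from $G_0$, and their union $G_1$ has $\Delta(G_1)\le K\eta n$.
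\end{lemma}

\begin{proof}
Let $h=|V(J)|$ and $K=2^{r+1}h^{r+1}/c$. For $i=1,\dots,m$ in turn, choose a uniformly random listed extension of $\phi_i$ which uses no edge of $G_0$ or of an earlier copy. Stop if some $(r-1)$-set lies in more than $K\eta n$ edges of the chosen copies. Every edge of $J$ has a vertex outside $R$. So before we stop, at most $|J|(K+1)\eta n^v\le cn^v/2$ extensions are forbidden at each step.

Fix an $(r-1)$-set $S$, and let $j_i=|S\cap\phi_i(R)|$. Whatever the earlier choices were, the vertex set of the $i$-th copy contains $S$ with probability at most $(2/c)h^rn^{-(r-1-j_i)}$. Grouping the indices according to $S\cap\phi_i(R)$, we see that these bounds add up to at most $\mu=2^rh^r\eta n/c$. Thus the number of copies containing $S$ is stochastically dominated by a sum of independent indicator variables with mean at most $\mu$. By Chernoff's inequality it exceeds $2\mu$ with probability at most $e^{-\mu/3}$.

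Each copy has at most $h$ edges through $S$, and $2\mu h=K\eta n$. A union bound over $S$ shows that with positive probability the process never stops.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}}:
Let $V(H)=[n]$, and take $\rho$ from Lemma \ref{fractional} and $C$ from Theorem \ref{omni}. Let $T$ and $F_0$ be the trade and the block from Lemma \ref{trade}, and let $c$ be the constant given by abundance for our $\varepsilon$. Let $J$ be the $r$-graph on $V(T)$ formed by the $r$-sets which lie in a block of $T$ but not in $F_0$. Take $K$ from Lemma \ref{greedy} for $J$, $R=F_0$ and $c$. Finally, fix $p>0$ sufficiently small in terms of all these constants.

\medskip
\emph{Step 1: the reserve.} Let $X$ contain each $r$-set independently with probability $p$. For an $r$-set $e$, let $Z_e$ count the edges $Q\supset e$ of $H$ whose $r$-subsets other than $e$ all belong to $X$. Since $\delta(H)\ge n/2$, we have $\E Z_e\ge2c'n^{q-r}$ for some $c'=c'(p,q,r)>0$.

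For $i\ge1$ there are $O(n^i)$ $r$-sets with exactly $i$ vertices outside $e$, and each affects $Z_e$ by $O(n^{q-r-i})$. The squares of these effects add up to $O(n^{2(q-r)-1})$. By the bounded differences inequality, $Z_e<c'n^{q-r}$ has probability $e^{-\Omega(n)}$. Using also Chernoff's inequality, we can fix $X$ such that
\begin{equation}\label{reserve}
\Delta(X)\le2pn\qquad\text{and}\qquad Z_e\ge c'n^{q-r}\ \text{ for every $r$-set $e$.}
\end{equation}

\medskip
\emph{Step 2: the absorber.} Apply Theorem \ref{omni} to obtain $A$ and $\cF$. Then $\Delta(X\cup A)\le4Cpn$. For $j<r$, a $j$-set lies in at most $4Cpn^{r-j}$ edges of $X\cup A$, and hence in at most $4C^2pn^{r-j}$ members of $\cF$.

For each $F\in\cF$ fix a bijection $F_0\to F$, and list its extensions which embed $T\setminus\{F_0\}$ in $H$. Apply Lemma \ref{greedy} with $G_0=X\cup A$ and $\eta=4C^2p$. We get copies $J_F$ of $J$, one for each $F\in\cF$, which are edge-disjoint from each other and from $X\cup A$. The side of $T$ which contains $F_0$ decomposes $J$ once $F_0$ is removed, and the other side decomposes $J\cup\binom{F_0}{r}$. Therefore
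\begin{equation}\label{switch}
\text{both } J_F \text{ and } J_F\cup\tbinom Fr \text{ can be decomposed by edges of } H.
\end{equation}
Let $G$ be obtained from $K_n^r$ by deleting $X$, $A$ and all the $J_F$. As $p$ is small, $\Delta(K_n^r\setminus G)\le(K+1)\eta n\le\rho n$.

\medskip
\emph{Step 3: covering most of $G$.} Let $t$ be the fractional $H$-decomposition of $G$ given by Lemma \ref{fractional}, and put $D_0=\rho n^{q-r}$. Select each clique $Q$ in its support independently with probability $D_0t(Q)\le1$. By Chernoff's inequality we may assume that every edge of $G$ lies in $(1\pm D_0^{-1/3})D_0$ selected cliques.

Form a $\binom qr$-graph whose vertices are the edges of $G$, with an edge $\binom Qr$ for each selected $Q$. Let $D=(1+D_0^{-1/3})D_0$ and $\sigma=1/(2q)$. Two distinct $r$-sets lie in at most $n^{q-r-1}\le D^{1-\sigma}$ common cliques. An $(r-1)$-set $S$ lies in $d(S)\ge n/2$ edges of $G$, so the set $\cE_S$ of selected cliques containing $S$ satisfies
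$$|\cE_S|=(1+o(1))\frac{D\,d(S)}{q-r+1}\ge D^{1+\sigma}.$$
Theorem \ref{nibble} gives edge-disjoint cliques of $G$, all in $H$, which cover $(1-o(1))d(S)$ of the edges through every $S$. Hence the uncovered part $G'$ of $G$ has $\Delta(G')=o(n)$.

\medskip
\emph{Step 4: covering the rest of $G$.} We apply Lemma \ref{greedy} again, now with $G_0=\emptyset$ and with $c'$ in place of $c$. The $r$-graph to be embedded is $K_q^r$ with one edge $R$ removed, and the injections map $R$ onto the edges of $G'$. The list for $e\in G'$ comes from the $q$-sets counted by $Z_e$. The hypotheses hold by \eqref{reserve} and because $\Delta(G')=o(n)$. We obtain edge-disjoint cliques, all in $H$, which cover $G'$ and otherwise use only edges of $X$.

\medskip
\emph{Step 5: absorption.} Let $L$ be the part of $X$ not used in Step 4. Then $K_n^r$ is the edge-disjoint union of $L$, $A$, the $J_F$, and the cliques chosen in Steps 3 and 4. The $r$-graph $A$ is divisible, by Theorem \ref{omni}(iii) applied to the empty $r$-graph. Each $J_F$ is divisible by \eqref{switch}. Since $K_n^r$ is divisible, so is $L$.

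Thus some $\cF'\subset\cF$ decomposes $L\cup A$. Use \eqref{switch} to decompose $J_F\cup\binom Fr$ for each $F\in\cF'$, and $J_F$ for each $F\in\cF\setminus\cF'$. Together with the cliques from Steps 3 and 4, this gives edges of $H$ which cover every $r$-set exactly once. \qed

\section{The tightness of Theorem \ref{main}}\label{sec-tight}

We begin with the usual obstruction to a perfect matching. Label about half of the vertices $0$ and the others $1$, and let $H$ consist of the $q$-sets with odd sum. If $H$ has a perfect matching, then the number of ones has the same parity as $n/q$. Changing at most one label rules this out.

The general construction uses labels in $\F_2^r$. For $(r,q)=(2,3)$ it is Lee's construction \cite{lee} written in algebraic form. Similar zero-sum configurations occur in the study of coboundary expansion \cite{wild}.

\begin{theorem}\label{tight}
For all $q>r\ge1$ and every admissible $n\ge q$, there is an $n$-vertex $q$-graph $H$ with $\delta(H)\ge(1-2^{-r})n-q-r$ which contains no $S(r,q,n)$.
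\end{theorem}

\begin{proof}
For a labelling $\ell=(\ell_1,\dots,\ell_r):[n]\to\F_2^r$, let $H_\ell$ consist of the $q$-sets whose labels have nonzero sum. Let $\mathcal S$ be any $S(r,q,n)$ on $[n]$. Modulo $2$, the number of its blocks outside $H_\ell$ equals
$$\sum_{Q\in\mathcal S}\ \prod_{i=1}^r\Big(1+\sum_{v\in Q}\ell_i(v)\Big)=\sum_{I\subset[r]}\ \sum_{(v_i)\in[n]^I}\lambda_{|\{v_i\,:\,i\in I\}|}\prod_{i\in I}\ell_i(v_i).$$
Denote the right-hand side by $\Phi(\ell)\in\F_2$. It does not depend on $\mathcal S$. So if $\Phi(\ell)=1$, then every Steiner system has a block outside $H_\ell$.

Start with a labelling which uses each label at most $\lceil n/2^r\rceil$ times, and fix distinct vertices $u_1,\dots,u_r$. Treat the $r$ bits $\ell_1(u_1),\dots,\ell_r(u_r)$ as variables, keeping all other bits fixed. Then $\Phi$ is a multilinear polynomial in these variables, and their product has coefficient $\lambda_r=1$. Hence some choice of the $r$ bits gives $\Phi(\ell)=1$.

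For this labelling, each label is used at most $\lceil n/2^r\rceil+r$ times. A $(q-1)$-set extends to an edge of $H_\ell$ by every further vertex, except those with one particular label. Therefore
$$\delta(H_\ell)\ge n-(q-1)-\lceil n/2^r\rceil-r\ge(1-2^{-r})n-q-r.\qedhere$$
\end{proof}

\section{Concluding Remarks}

Theorems \ref{main} and \ref{tight} leave a gap of $o(n)$. We expect that codegree $(1-2^{-r})n+O(1)$ is always enough. This holds for $r=1$ by \cite{rrs}, and it is the form in which Lee stated his conjecture for triple systems. Our proof uses the extra $\varepsilon n$ to embed many edge-disjoint trades, so it does not give such a bound.

For $r\ge2$ the constant in Lemma \ref{cancel} is not best possible. For example, \eqref{smallk} gives $3.19$ in place of $4$ and $5.1$ in place of $8$. Section \ref{sec-frac} works with any valid constant, so for $r\ge2$ fractional Steiner systems are forced at a strictly lower codegree than genuine ones. It would be interesting to find the best constant in Theorem \ref{local}, and in particular to decide whether it decays exponentially in $r$ when $q=r+1$.

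Lee's question also makes sense for designs in which every $r$-set lies in exactly $\lambda>1$ blocks, and we have not treated these. The proof of Theorem \ref{tight} applies unchanged when $\lambda$ is odd. For even $\lambda$ the leading coefficient of $\Phi$ vanishes, and the threshold may depend on the prime factors of $\lambda$.

\end{document}
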